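\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\def\HH{{\mathbb H}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\RP{{\mathbb{RP}}}
\newcommand{\sd}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\LARGE\bf On the dimension of projective reflection groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{12pt}

\section*{Introduction}

Let $\Omega\subset\RP^n$ be a {\it properly convex domain}, that is, an open
set which is convex and bounded in some affine chart. A discrete group
$\Gamma$ of projective automorphisms of $\Omega$ {\it divides} $\Omega$ if
$\Omega/\Gamma$ is compact. A {\it projective Coxeter polytope} is a convex
polytope $P$ with a projective reflection chosen in each facet, such that
the images of the interior of $P$ under the group generated by these
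reflections are pairwise disjoint~\cite{V71}. The polytope is {\it perfect}
if all its vertices have finite stabilizers. It is {\it quasi-perfect} if
every vertex with infinite stabilizer is a {\it cusp}, which means that its
link is a compact Euclidean Coxeter polytope. A reflection group dividing
$\Omega$ has a perfect fundamental polytope, and quasi-perfect polytopes
play the same role for actions of finite covolume~\cite{Mar},~\cite{FH}.

When $\Omega$ is an ellipsoid, these are the compact and the finite volume
Coxeter polytopes of the hyperbolic space $\HH^n$, and their dimension is
bounded. Vinberg~\cite{V84} obtained $n\le 29$ in the compact case.
Prokhorov~\cite{Pr} and Khovanskij~\cite{Kh} obtained $n\le 995$ for finite
volume, and Guo and Zheng~\cite{GZ} have lowered this to $n\le 81$ (see
also~\cite{Ko}). Examples exist for $n=8$~\cite{Bu} and $n=21$~\cite{Bo}
respectively. The upper bounds go back to Nikulin's inequalities, the
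simplest of which is the following.

\begin{prop}[Nikulin~\cite{Ni}]
\label{nik}
The average number of sides of a $2$-face of a simple $n$-polytope,
$n\ge 4$, is less than $4+\frac{4}{n-2}$.
\end{prop}

Januszkiewicz and \'Swi\c{a}tkowski~\cite{JS} carried Vinberg's argument over
to Gromov hyperbolic Coxeter groups which are virtual Poincar\'e duality
groups. By~\cite{B1}, this covers the reflection groups dividing strictly
convex domains. Le~\cite{Le} bounded the dimension of relatively hyperbolic
Coxeter groups of manifold type whose maximal flats have codimension one.
A projective reflection group, however, need not be Gromov
hyperbolic~\cite{B4}, and its maximal flats may have larger
codimension~\cite{CLM}. To our knowledge, it has remained open whether the
dimension of such groups is bounded. We show that it is.

\begin{theorem}
\label{t1}
For $n>62$, the simplex is the only properly convex domain in $\RP^n$
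divided by a group generated by reflections.
\end{theorem}

\begin{theorem}
\label{t2}
For $n>189$, the reflection group of every quasi-perfect projective Coxeter
$n$-polytope is virtually abelian.
\end{theorem}

The proof uses only Coxeter diagrams, and it also gives a statement about
abstract groups. Here $F_2$ is the free group of rank two.

\begin{theorem}
\label{t3}
Let a finitely generated Coxeter group be a virtual Poincar\'e duality
group of dimension $n>189$. Then it is virtually abelian or contains
$\Z\times F_2$.
\end{theorem}

In the terms of~\cite{Ca}, Theorem~\ref{t3} bounds the dimension of all such
groups with isolated flats, apart from the virtually abelian ones, with no
restriction on the dimensions of the flats. We do not expect the constants
to be sharp, and for polytopes in $\HH^n$ the bounds of~\cite{V84}
and~\cite{GZ} are smaller.

The difficulty is that a flat may produce a face which is a simplex of large
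dimension. A vertex of that face lies in quadratically many triangles,
whereas Vinberg's count needs a linear bound. We overcome this with the idea
used by Felikson and Tumarkin~\cite{FT} for simple ideal polytopes. A
parabolic diagram may be long, but a node attached to it creates a small
indefinite subdiagram, and any two such subdiagrams have to be joined. Hence
two distant nodes of a parabolic diagram cannot give a $2$-face with few
sides. In~\cite{FT} this is applied at ideal vertices. We apply it to edges
lying in flats, and find that such an edge forces an additional side on the
$2$-faces leaving the flat. The additional sides compensate for the
triangles. The weighting of plane angles by distances in a diagram is taken
from~\cite{Ni} and~\cite{V84}, and the use of minimal indefinite diagrams
from~\cite{Pr}. Plane angles at hyperbolic cusps are also weighted
in~\cite{GZ}.

In Section~\ref{diag} we translate the problem into conditions on a Coxeter
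diagram. In Section~\ref{flat} we describe the faces lying in flats and
bound from below the number of sides of the other $2$-faces. In
Section~\ref{res} we add a remainder term to Nikulin's estimate and prove
the theorems.

\section{Coxeter diagrams}
\label{diag}

The nodes of the {\it Coxeter diagram} $\Sigma$ of a finitely generated
Coxeter group are its standard generators. Two nodes are {\it joined}, by an
edge labeled with the order of their product, if they do not commute.
Subdiagrams are always induced, and we identify them with their sets of
nodes. For $M\subset\Sigma$, let $M^\perp$ consist of the nodes outside $M$
which are not joined with $M$.

A diagram is {\it elliptic} if its group is finite. A connected diagram is
{\it parabolic} if it is one of the affine diagrams
$\widetilde A_k,\dots,\widetilde G_2$. In particular, an edge labeled by
$\infty$ is always regarded as the parabolic diagram $\widetilde A_1$. A
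diagram is {\it indefinite} unless all its components are elliptic or
parabolic. We use the following facts from the classification,
see~\cite[Ch.~2 and \S\S6.8--6.9]{Hu}.

\begin{itemize}
\item Proper subdiagrams of a connected parabolic diagram are elliptic.
Hence a connected diagram properly containing a parabolic one is indefinite.

\item A minimal non-elliptic diagram is connected. It is either parabolic or
a Lann\'er diagram, and Lann\'er diagrams have at most $5$ nodes.

\item A minimal indefinite diagram is connected and has at most $10$ nodes.
Each of the three such diagrams with $10$ nodes contains $\widetilde E_8$.
\end{itemize}

The {\it nerve} of $\Sigma$ is the simplicial complex formed by its elliptic
subdiagrams. A {\it homology $(n-1)$-sphere} is a pure $(n-1)$-dimensional
complex in which the link of every simplex with $j\ge 0$ vertices has the
real homology of $S^{n-1-j}$. We consider the following conditions.

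\begin{itemize}
\item[{\sc (i)}] $\Sigma$ is indefinite, and its nerve is a homology
$(n-1)$-sphere.

\item[{\sc (ii)}] $M^\perp$ is elliptic for every connected indefinite
$M\subset\Sigma$.

\item[{\sc (iii)}] $M^\perp$ is elliptic for every connected non-elliptic
$M\subset\Sigma$, and all connected parabolic subdiagrams of $\Sigma$ are of
the type $\widetilde A$.
\end{itemize}

Condition {\sc (ii)} appears in~\cite{Ca}, and the stronger condition
{\sc (iii)} in~\cite{DGKLM}. All three theorems will follow from the next
statement.

\begin{prop}
\label{main}
Conditions {\sc (i)} and {\sc (ii)} imply $n\le 189$. Conditions {\sc (i)}
and {\sc (iii)} imply $n\le 62$.
\end{prop}

Let $P$ be a projective Coxeter $n$-polytope with group $\Gamma$. We view $P$
as the set of rays of a pointed cone $\{x\in\R^{n+1}: f_s(x)\le 0\}$, where
$s$ runs over the facets. The reflections are $x\mapsto x-f_s(x)v_s$, with
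$f_s(v_s)=2$. Put $A_{st}=f_s(v_t)$, and let $A_M$ be the principal
submatrix indexed by $M$. For $x\in P$, let $\Sigma_x$ be the set of facets
containing $x$. The following is contained in~\cite{V71}; see
also~\cite[\S2]{Mar}.

\begin{itemize}
\item $\Gamma$ is a Coxeter group with these reflections as generators. We
denote its diagram by $\Sigma(P)$. For $s\ne t$ we have $A_{st}<0$ if $s$
and $t$ are joined, and $A_{st}=0$ otherwise.

\item For connected $M$ there is a vector $c>0$ with $A_Mc>0$, $A_Mc=0$ or
$A_Mc<0$. Accordingly, $M$ has {\it positive}, {\it zero} or {\it negative}
type. The type is positive exactly when $M$ is elliptic, and then $A_M$ has
an inverse with non-negative entries. A diagram of zero type is parabolic,
and a parabolic diagram other than $\widetilde A_k$ has zero type.

\item If $P$ is quasi-perfect, then $\Sigma_x$ is elliptic unless $x$ is a
cusp. At a cusp, all components of $\Sigma_x$ have zero type.
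\end{itemize}

\begin{lemma}
\label{proj}
Suppose that $\Gamma$ is not virtually abelian. If $P$ is perfect, then
$\Sigma(P)$ satisfies {\sc (i)} and {\sc (iii)}. If $P$ is quasi-perfect,
then $\Sigma(P)$ is contained in a diagram satisfying {\sc (i)} and
{\sc (ii)} with the same $n$.
\end{lemma}

\begin{proof}
The diagram $\Sigma(P)$ is indefinite since $\Gamma$ is not virtually
abelian.

{\bf 1.} Let $U$ be elliptic, and let $x$ be an interior point of the cone.
Put $c=-A_U^{-1}(f_t(x))_{t\in U}\ge 0$ and $x'=x+\sum_{t\in U}c_tv_t$. Then
$f_t(x')=0$ for $t\in U$, and $f_s(x')<0$ for $s\notin U$. Thus
$U=\Sigma_{x'}$. The forms $f_t$, $t\in U$, are independent, so $U$ defines
a face of codimension $|U|$.

{\bf 2.} Let $M$ be connected and non-elliptic. Take $c>0$ as in the
definition of the type, and put $x=\sum_{t\in M}c_tv_t$.

If the type is negative, then $x$ is a point of $P$ with $\Sigma_x=M^\perp$.
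The same holds for $x+\varepsilon v_t$, where $t\in M$ and $\varepsilon$ is
small. The vectors $x$ and $v_t$ are not proportional, because the numbers
$f_s(v_t)$, $s\in M$, take both signs. So we get infinitely many points of
$P$. They cannot all be cusps, and therefore $M^\perp$ is elliptic.

In particular, all components of $\Sigma(P)$ but the indefinite one are
elliptic. Hence, if $M$ has zero type, some node outside $M$ is joined with
$M$, and $x\ne 0$. Then $x$ is a cusp with $\Sigma_x=M\cup M^\perp$. No
other point of $P$ lies on all facets from $M$, since otherwise a whole
segment would consist of cusps.

{\bf 3.} If $P$ is perfect, Step~1 shows that $P$ is simple and dual to the
nerve. Step~2 shows that zero type does not occur, and {\sc (iii)} follows.

{\bf 4.} Let $P$ be quasi-perfect. For each cusp $x$ add a node $q_x$, not
joined with $\Sigma_x$ and joined by edges labeled by $\infty$ with all other
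nodes, old and new. By Step~1, cutting off the cusps of $P$ gives a simple
polytope dual to the nerve of the new diagram. This proves {\sc (i)}.

Suppose that $M$ is connected and indefinite, and $N\subset M^\perp$ is
connected and non-elliptic. By Step~2, one of them contains a new node
$q_x$. The other one, say $Y$, lies in $\Sigma_x$, so it is a component of
$\Sigma_x$. By Step~2 again, $Y\cup Y^\perp=\Sigma_x\cup\{q_x\}$ in the new
diagram. This subdiagram contains $M$ but is not indefinite, which is
impossible.
\end{proof}

\subsubsection*{Notation}

From now on $\Sigma$ satisfies {\sc (i)} and {\sc (ii)}, and $n\ge 3$. We
treat both parts of Proposition~\ref{main} together. In the {\it general
case} we put $D=14$. In the {\it compact case} we also assume {\sc (iii)}
and put $D=7$.

$\bullet$ We write $\sd{T,a,b,\dots}$ for $T\cup\{a,b,\dots\}$, and
$t_+=\max(t,0)$. The {\it distance} between nodes of a diagram is the least
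number of edges in a path connecting them inside that diagram.

$\bullet$ We speak of the nerve as if it were dual to a simple polytope $P$.
Thus a {\it $k$-face} $F$ corresponds to an elliptic subdiagram $\Sigma_F$
with $n-k$ nodes, and $F\subset F'$ means $\Sigma_F\supset\Sigma_{F'}$. The
number of $j$-faces of $F$ is $\alpha_j^F$.

$\bullet$ By {\sc (i)}, an edge $e$ has two vertices, with diagrams
$\sd{\Sigma_e,u}$ and $\sd{\Sigma_e,u'}$. We call $u,u'$ the {\it end nodes}
of $e$. As in~\cite{FT}, $\sd{\Sigma_e,u,u'}$ is the {\it complete diagram}
of $e$.

$\bullet$ By {\sc (i)}, a $2$-face $F$ with diagram $T$ is a polygon. We
identify its sides with the nodes $s\notin T$ for which $\sd{T,s}$ is
elliptic. Two sides $s,s'$ are adjacent exactly when $\sd{T,s,s'}$ is
elliptic. The angle between them is {\it marked} if their distance in
$\sd{T,s,s'}$ is at most $D$. Let $K(F)$ be the number of sides of $F$, and
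$w(F)$ the number of its marked angles.

\begin{lemma}
\label{pairs}
An elliptic or connected parabolic diagram with $N$ nodes has at most $DN$
pairs of nodes at distance at most $D$.
\end{lemma}

\begin{proof}
We may assume that the diagram is connected and $N>2D+1$. It is then a
cycle, or a path with at most two additional leaves attached next to its
ends. A cycle has exactly $DN$ such pairs. A path with $N'\ge D$ nodes has
$DN'-D(D+1)/2$ of them, and each additional leaf adds at most $D+2$.
\end{proof}

\begin{lemma}
\label{paths}
Let $a,b,c,d$ denote distinct sides of a $2$-face with diagram $T$. Call two
sides $s,s'$ near if their distance in $\sd{T,s,s'}$ is at most $D$.
\begin{itemize}
\item[(a)] If $\sd{T,a,b,c}$ is indefinite, while $\sd{T,a,b}$, $\sd{T,b,c}$
and $\sd{T,a,c}$ are not, then at least two of the three pairs among $a,b,c$
are near.
\item[(b)] If $\sd{T,a,c}$ and $\sd{T,b,d}$ are indefinite, then one of
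$a,c$ is near to one of $b,d$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that in the compact case a minimal indefinite subdiagram has at most
$9$ nodes, as $\widetilde E_8$ is excluded.

(a) A minimal indefinite $M\subset\sd{T,a,b,c}$ contains $a,b,c$. A shortest
path in $M$ from any one of these nodes to the set of the other two has its
inner nodes in $T$, and its length is at most $|M|-2\le D$. So each of the
three nodes belongs to a near pair.

(b) Choose minimal indefinite subdiagrams $M_1\subset\sd{T,a,c}$ and
$M_2\subset\sd{T,b,d}$. Every non-elliptic subdiagram of $M_1$ contains $a$
and $c$. If it is connected, define its {\it radius} as the largest distance
from one of its nodes to $\{a,c\}$. For subdiagrams of $M_2$ use $\{b,d\}$.
The radius of a diagram with $N$ nodes is at most $N-2$. The radius of
$\widetilde E_8$ is at most $6$, because its diameter $7$ is attained by only
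one pair of nodes.

In the general case put $N_1=M_1$. Its radius is at most $7$, since it has
at most $9$ nodes or is $\widetilde E_8$ with one more node. If $M_2$ has
$10$ nodes, let $N_2\subset M_2$ be of the type $\widetilde E_8$. Otherwise
let $N_2$ be a minimal non-elliptic subdiagram of $M_2$, which has at most
$8$ nodes. The radius of $N_2$ is at most $6$.

In the compact case let $N_i$ be a minimal non-elliptic subdiagram of $M_i$.
It has at most $5$ nodes or is a cycle with at most $8$ nodes, so its radius
is at most $3$.

By {\sc (ii)} or {\sc (iii)} respectively, $N_1$ and $N_2$ intersect or are
joined. Hence a shortest path from $\{a,c\}$ to $\{b,d\}$ in $N_1\cup N_2$
has length at most $7+1+6$ or $3+1+3$. Its inner nodes lie in $T$.
\end{proof}

\section{Flat faces and estimate for the number of sides of a 2-face}
\label{flat}

The complete diagram of an edge has $n+1$ nodes, so it is not elliptic. If
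it is not indefinite, it has exactly one parabolic component, and this
component contains both end nodes.

\begin{lemma}
\label{faces}
Suppose that the complete diagram of an edge $e$ has a parabolic component
$L$. Then the diagram $\Theta=L\cup L^\perp$ consists of parabolic components
$L_1=L,L_2,\dots,L_r$ and a non-empty elliptic part $R$, and
$L_i\cup L_i^\perp=\Theta$ for all $i$. The face $\Delta$ with diagram $R$
contains $e$ and is combinatorially a product of simplices of dimensions
$k_i=|L_i|-1$. Its vertices are exactly the vertices whose diagrams lie in
$\Theta$.
\end{lemma}

\begin{proof}
By {\sc (ii)}, the diagram $L'\cup L'^\perp$ is not indefinite for any
connected parabolic $L'$. This gives the decomposition of $\Theta$. The
diagram $L_i\cup L_i^\perp$ contains $\Theta$ and is not indefinite. So $L$
is one of its components, and it equals $\Theta$.

The maximal elliptic subdiagrams of $\Theta$ are obtained by deleting one
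node from each $L_i$. The diagrams of the vertices of $e$ are among them, so
all of them have $n$ nodes. Thus the link of $R$ in the nerve contains the
join of the boundaries of the simplices $L_1,\dots,L_r$, which is a sphere of
the same dimension as the link. The link is a homology sphere, so the two
coincide. If $R$ were empty, we would get $\Sigma=\Theta$, contrary to
{\sc (i)}.
\end{proof}

A face $\Delta$ obtained in this way is called {\it flat} if its dimension
$k=\sum k_i$ is at least $2$. We write $m=n-k\ge 1$ for its codimension. The
complete diagram of an edge of $\Delta$ has one of the $L_i$ as its parabolic
component. Therefore {\it an edge lies in at most one flat face}.

The edges of $\Delta$ at a vertex $V$ are obtained by deleting from
$\Sigma_V$ a node of $\Sigma_V\setminus R$. This set has $k$ nodes and is a
union of components of $\Sigma_V$. Different flat faces through $V$ give
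disjoint sets, so the sum of their dimensions is at most $n$.

An edge of a flat face is {\it long} if the distance between its end nodes
in the corresponding $L_i$ exceeds $D$. A $2$-face is {\it ordinary} if it
lies in no flat face.

\begin{lemma}
\label{perp}
Let $F$ be an ordinary $2$-face with diagram $T$.
\begin{itemize}
\item[(a)] If $s,t,s'$ are consecutive sides and $\sd{T,s,t,s'}$ has a
parabolic component $L$, then $t\in L^\perp$. In particular, $L$ is a
component of $\sd{T,s,s'}$, and the sides $s,s'$ are not adjacent.
\item[(b)] If $s,s'$ are sides and $\sd{T,s,s'}$ has a parabolic component
$L$, then at most one side of $F$ lies in $L^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{faces} to the side $t$. We have $s,s'\in L$. If also
$t\in L$, then $R\subset T$, and $F$ lies in the flat face $\Delta$.

(b) Again $s,s'\in L$. For a side $t\in L^\perp$, the diagram $\sd{T,s,t}$
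consists of the elliptic diagrams $L\setminus\{s'\}$ and
$\sd{T\setminus L,t}$, which are not joined. So $t$ is adjacent to $s$, and
likewise to $s'$, and Lemma~\ref{faces} applies to the side $t$. If there
are two such sides, $F$ is a quadrilateral, and the diagrams of all its
vertices lie in $L\cup L^\perp$. Then $F$ lies in a flat face.
\end{proof}

The next lemma is the counterpart of the lemmas on triangles and
quadrilaterals in~\cite{FT}. Long sides take the place of ideal vertices.

\begin{lemma}
\label{five}
If an ordinary $2$-face $F$ has $\nu\ge 0$ pairwise non-adjacent long sides,
then $K(F)+w(F)\ge 5+\nu$.
\end{lemma}

\begin{proof}
Let $T=\Sigma_F$. Delete these $\nu$ sides from the cyclic sequence of sides.
There remain $K'=K(F)-\nu\ge 2$ sides, and we have to show that
$w(F)\ge 5-K'$.

Let $s,s'$ be consecutive in the new sequence. Either they are adjacent in
$F$, or a deleted side $t$ lies between them. In the latter case, by
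Lemma~\ref{perp}(a), they lie at distance greater than $D$ in a parabolic
component $L$ of $\sd{T,s,s'}$, and $t\in L^\perp$. In both cases
$\sd{T,s,s'}$ is not indefinite, and if $s,s'$ are near, they form a marked
angle of $F$.

{\bf 1.} Let $K'=2$. Then $F$ is a triangle with one deleted side, or a
quadrilateral with two opposite deleted sides. These are excluded by parts
(a) and (b) of Lemma~\ref{perp} respectively.

{\bf 2.} Let $K'=3$, with remaining sides $a,b,c$. If $\sd{T,a,b,c}$ is
indefinite, then $w(F)\ge 2$ by Lemma~\ref{paths}(a). Otherwise this diagram,
having $n+1$ nodes, has a parabolic component $L$, which contains at least
two of $a,b,c$.

If $L$ contains all three, they are pairwise adjacent, and this contradicts
Lemma~\ref{perp}(a). If $L$ contains only $a$ and $b$, then $c\in L^\perp$.
The sides $a,b$ are not adjacent, so a deleted side lies between them, and it
also belongs to $L^\perp$. This contradicts Lemma~\ref{perp}(b).

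{\bf 3.} Let $K'=4$, with remaining sides $a,b,c,d$ in cyclic order. The
diagrams $\sd{T,a,c}$ and $\sd{T,b,d}$ are not elliptic. If both are
indefinite, then $w(F)\ge 1$ by Lemma~\ref{paths}(b). Otherwise we may
assume that $\sd{T,a,c}$ is not indefinite, so it has a parabolic component
$L$. By Lemma~\ref{perp}(b), one of $b,d$, say $b$, is joined with $L$. Then
$\sd{T,a,b,c}$ is indefinite. By Lemma~\ref{paths}(a), $b$ is near to $a$ or
to $c$, and again $w(F)\ge 1$.
\end{proof}

For a flat face $\Delta$ of dimension $k$ put
$$
p(\Delta)=\begin{cases}
0, & k<n/3,\\
3k/n-1, & n/3\le k\le 2n/3,\\
1, & k>2n/3.
\end{cases}
$$
In the last case we call $\Delta$ {\it big}. Two different flat faces with a
common vertex satisfy $p(\Delta)+p(\Delta')\le 1$, and big faces are pairwise
disjoint. Give every long edge of $\Delta$ the weight $p(\Delta)$. For an
ordinary $2$-face $F$, let $\ell(F)$ be the total weight of its long sides.

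\begin{lemma}
\label{weights}
Every ordinary $2$-face $F$ satisfies $K(F)+w(F)\ge 5+\ell(F)$.
\end{lemma}

\begin{proof}
First suppose that all sides $s_i$, $i\in\Z/K(F)$, are long. We claim that
$K(F)$ is even. Let $T=\Sigma_F$, and let $L^i$ be the parabolic component of
$\sd{T,s_{i-1},s_{i+1}}$. The nodes $s_{i-1},s_{i+1}$ lie in it at distance
at least $8$, so $L^i$ is of the type $\widetilde A$, $\widetilde B$,
$\widetilde C$ or $\widetilde D$. In these diagrams, a component of
$L^i\setminus\{s_{i-1},s_{i+1}\}$ with at least $4$ nodes is of the type $A$
if it is joined with both deleted nodes, and of the type $B$ or $D$
otherwise.

Let $Y$ be the component of $T$ containing the inner nodes of a shortest
path from $s_0$ to $s_2$ in $L^1$. It has at least $7$ nodes and is of the
type $A$. Being joined with $s_2$, it is a component of
$L^3\setminus\{s_2,s_4\}$, so it is joined with $s_4$. By induction $Y$ is
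joined with every $s_{2j}$. On the other hand, $Y$ is not joined with $s_1$
by Lemma~\ref{perp}(a). This proves the claim.

Thus, for any ordinary $F$, the long sides form either an even cycle or a
disjoint union of paths. Taking every second long side, and starting at an
end in each path, we obtain $\nu$ pairwise non-adjacent sides. All long
sides split into $\nu$ groups, each consisting of one side or of two adjacent
sides. Two adjacent long sides lie in different flat faces, since $F$ is
ordinary. So each group has weight at most $1$, whence $\ell(F)\le\nu$, and
Lemma~\ref{five} applies.
\end{proof}

\section{Absence of projective reflection groups\\ in large dimensions}
\label{res}

For a $k$-face $F$, where $F=P$ is allowed, define $h_i(F)$ and $\Phi(F)$ by
$$
\sum_{i=0}^k h_i(F)t^i=\sum_{j=0}^k\alpha_j^F(t-1)^j,\qquad
\Phi(F)=\sum_{i=0}^k h_i(F)(k-2i)^2 .
$$
We have $\alpha_j^F=\sum_i\binom ij h_i(F)$ and $2\alpha_1^F=k\alpha_0^F$,
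which gives $\Phi(F)=8\alpha_2^F-k(k-2)\alpha_0^F$. The $2$-faces of $F$ have
$\binom k2\alpha_0^F$ angles in total. Therefore
\begin{equation}
\label{phi}
2\sum_{G\subset F,\ \dim G=2}\bigl(4-K(G)\bigr)=\Phi(F)-k\alpha_0^F .
\end{equation}
Proposition~\ref{nik} is the inequality $\Phi(P)>0$. We need a larger lower
bound when $P$ has big faces.

We use the following standard facts, see~\cite[Ch.~II]{St}. For a homology
sphere, $h_i=h_{k-i}$. The face rings of a homology sphere and of its stars
are Cohen--Macaulay. The quotient of such a ring by a linear system of
parameters has graded pieces of dimensions $h_i$, where for a star one takes
the numbers $h_i$ of the link. In particular, $h_i\ge 0$. We also use the
hard Lefschetz theorem for a product of projective spaces: in the ring
$\R[y_1,\dots,y_r]/(y_1^{k_1+1},\dots,y_r^{k_r+1})$, multiplication by
$(y_1+\dots+y_r)^m$ is injective in degree $j$ whenever $2j+m\le\sum k_i$.

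The next two lemmas replace Khovanskij's estimate~\cite{Kh} for non-simple
vertices. Comparing a face ring with the rings of its stars is a known
technique, see for instance~\cite{Sw}.

\begin{lemma}
\label{h}
For $i<n/2$ we have $h_i(P)\ge\sum h_{i-m}(\Delta)$, where the sum is taken
over all big faces $\Delta$, and $m$ is the codimension of $\Delta$.
\end{lemma}

\begin{proof}
Let $\theta$ be a collection of $n$ linear forms in the variables $x_s$,
$s\in\Sigma$. Let $B$ and $B(\Delta)$ be the quotients by $\theta$ of the
real face rings of the nerve and of the star of $R=\Sigma_\Delta$. Put
$x_\Delta=\prod_{t\in R}x_t$.

Fix $\Delta$, and consider the following special $\theta$. Its first $k$
forms identify all variables $x_s$, $s\in L_i$, with one variable $y_i$, for
$i=1,\dots,r$. The other $m$ forms identify each $x_t$, $t\in R$, with
$y_1+\dots+y_r$. Then
$B(\Delta)=\R[y_1,\dots,y_r]/(y_1^{k_1+1},\dots,y_r^{k_r+1})$ and
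$x_\Delta=(y_1+\dots+y_r)^m$. So $\theta$ is a system of parameters for the
star, and multiplication by $x_\Delta$ is injective on $B(\Delta)_j$ for
$2j+m\le k$. The dimensions of the spaces $B(\Delta)_j$ are the same for all
systems of parameters, so these two properties hold on a non-empty Zariski
open set of $\theta$. Hence we can choose one system of parameters $\theta$
for the nerve which has them for all big faces.

Multiplication by $x_\Delta$ defines a map $B(\Delta)_{i-m}\to B_i$, because
$x_\Delta$ annihilates the monomials not supported on the star. Compose it
with the restriction $B_i\to B(\Delta')_i$. For a big face
$\Delta'\ne\Delta$ the composition is zero, since $\Delta$ and $\Delta'$ are
disjoint. For $\Delta'=\Delta$ it is injective, since $2(i-m)+m<k$. Thus the
map $\bigoplus_\Delta B(\Delta)_{i-m}\to B_i$ is injective.
\end{proof}

For a flat face $\Delta$ with factors of dimensions $k_1,\dots,k_r$ put
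$$
\lambda=\sqrt{1+\textstyle\sum k_i(k_i+2)}\le k+1,\qquad
z=\textstyle\sum (k_i-2D)_+ .
$$
Define $\psi(q)=q^2/3$ for $0\le q\le m$, and $\psi(q)=mq-m^2+m^3/(3q)$ for
$q\ge m$. Let $X(\Delta)=\psi(\lambda)$ if $\Delta$ is big, and
$X(\Delta)=(\lambda^2-1)/3$ otherwise.

\begin{lemma}
\label{rem}
With both sums taken over all flat faces,
$$
\Phi(P)-\sum_\Delta\Phi(\Delta)\ge-\sum_\Delta\alpha_0^\Delta X(\Delta).
$$
\end{lemma}

\begin{proof}
For a flat face $\Delta$, let $\sigma$ be the random variable equal to $k-2j$
with probability $h_j(\Delta)/\alpha_0^\Delta$. Since
$\sum h_j(\Delta)t^j=\prod(1+t+\dots+t^{k_i})$, it is a sum of independent
variables uniformly distributed on the sets $\{-k_i,-k_i+2,\dots,k_i\}$.
Hence
$$
\Phi(\Delta)/\alpha_0^\Delta={\bf E}\,\sigma^2=(\lambda^2-1)/3 .
$$
Lemma~\ref{h} and the symmetry of the numbers $h_i$ give
$$
\Phi(P)=2\sum_{i<n/2}h_i(P)(n-2i)^2\ge
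\sum_{\Delta\ {\rm big}}\alpha_0^\Delta\,{\bf E}\,(|\sigma|-m)_+^2 .
$$
It remains to show that
${\bf E}\bigl(\sigma^2-(|\sigma|-m)_+^2\bigr)\le\psi(\lambda)$.

The sequence $h_j(\Delta)$ is symmetric and unimodal. So the distribution of
$\sigma$ is a mixture of uniform distributions on the $q$-element sets
$\{-(q-1),-(q-3),\dots,q-1\}$. The sum of squares of such a set is
$(q^3-q)/3$, and thus the mean value of $q^2$ in the mixture is $\lambda^2$.
For fixed $q$, the mean value of $\sigma^2-(|\sigma|-m)_+^2$ equals
$(q^2-1)/3$ if $q\le m$, and equals
$$
\frac{q^3-q-(q-m)^3+(q-m)}{3q}=\psi(q)-\frac m{3q}
$$
if $q\ge m$. In both cases it is at most $\psi(q)$. The derivative of $\psi$
with respect to $q^2$ equals $1/3$ for $q\le m$ and
$\frac{m}{2q}-\frac{m^3}{6q^3}$ for $q\ge m$. It is positive and
non-increasing, so $\psi$ is an increasing concave function of $q^2$.
Jensen's inequality completes the proof.
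\end{proof}

The contribution of a flat face to each of its vertices will be
$$
g(\Delta)=km-5X(\Delta)+4p(\Delta)mz .
$$

\begin{lemma}
\label{num}
Suppose that $n\ge 190$ in the general case, or $n\ge 63$ in the compact
case. Let $\Delta$ be a flat face.
\begin{itemize}
\item[(a)] If $k<n/3$, then $g(\Delta)\ge k\bigl(n-2-\frac{8k+4}3\bigr)>0$.
\item[(b)] If $n/3\le k\le 2n/3$, then $g(\Delta)>0$.
\item[(c)] If $k>2n/3$, then $g(\Delta)>m(\mu-n+2)$, where
$$\mu=\max\Bigl\{4\min(m,2D+1),\ \frac{8m+4}3\Bigr\}.$$
\end{itemize}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}
\label{lam}
5\lambda\le k+4z+n-2 .
\end{equation}
In the compact case $\Delta$ is a simplex by {\sc (iii)}. So $\lambda=k+1$
and $z\ge k-14$, which gives $5\lambda\le k+4z+61$.

In the general case put $z_i=(k_i-28)_+$. Then
$k_i^2\le 28k_i+28z_i+z_i^2$, and therefore
$\lambda^2\le 1+30k+28z+z^2$. Consider the function
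$$
z\mapsto 5\sqrt{1+30k+28z+z^2}-4z .
$$
At $z=0$ it is less than $k+188$, since
$(k+188)^2-25(1+30k)=(k-187)^2+350$. If $z>0$, then $z\le k-28$. For such $k$
the function is convex, and at $z=k-28$ it equals $k+117$. Hence
$5\lambda\le k+4z+188$, and \eqref{lam} is proved.

(a) This follows from $\lambda^2-1\le k(k+2)$ and $n>30$.

(b) Put $y=k/n\in[1/3,2/3]$. By~\eqref{lam}, $g(\Delta)$ is at least
$$
G(\lambda)=km-\tfrac53(\lambda^2-1)+(3y-1)\,m\,(5\lambda-k-n+2)_+ .
$$
Let $\lambda_1=(k+n-2)/5$. The function $G$ decreases on $[0,\lambda_1]$ and
is concave on $[\lambda_1,k+1]$, so it suffices to check the points
$\lambda_1$ and $k+1$. We have
$$
G(\lambda_1)>n^2\Bigl(y(1-y)-\frac{(1+y)^2}{15}\Bigr)>0,
$$
since the bracket is concave in $y$ and equals $14/135$ and $5/135$ at the
ends of the interval. Next,
\begin{multline*}
G(k+1)=n^2\Bigl(\frac1{27}+12\bigl(y-\tfrac13\bigr)\bigl(\tfrac23-y\bigr)
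\bigl(y-\tfrac{13}{36}\bigr)\Bigr)\\
+n\Bigl(7(3y-1)(1-y)-\frac{10y}3\Bigr).
\end{multline*}
The first bracket is at least $\frac1{27}-\frac{4}{72^2}>\frac1{28}$. The
second one is concave and equals $-10/9$ and $1/9$ at the ends of the
interval. So $G(k+1)>n^2/28-10n/9>0$.

(c) Put $\lambda_2=(k+4z+n-2)/5$. Then $\lambda_2\ge\lambda$ by~\eqref{lam},
and $\lambda_2\ge m$ because $3m\le n-1$. Since $\psi$ increases,
$$
\frac{g(\Delta)}m\ge k+4z-\frac{5\psi(\lambda_2)}m=\varphi(m)-n+2,
\qquad\mbox{where}\quad \varphi(t)=5t-\frac{5t^2}{3\lambda_2}.
$$
In the general case $\lambda_2>(5n/3-2)/5>62$, and in the compact case
$\lambda_2\ge k+1>43$. In both cases $2D+1<3\lambda_2/5$, so $\varphi(t)>4t$
for $0<t\le 2D+1$. As $\varphi$ increases on $[0,\lambda_2]$, we get
$\varphi(m)>4\min(m,2D+1)$. For $m\le 2$ this also gives
$\varphi(m)>(8m+4)/3$. For $m\ge 3$ we use $\lambda_2\ge m$ to obtain
$\varphi(m)\ge 10m/3>(8m+4)/3$.
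\end{proof}

\noindent
{\bf Proof of Proposition~\ref{main}.\ }
Suppose that $n\ge 190$ in the general case, or $n\ge 63$ in the compact
case. Below, $F$ runs over the ordinary $2$-faces, $V$ over the vertices, and
$\Delta$ over the flat faces. By Lemma~\ref{weights},
\begin{equation}
\label{sum}
\sum_F\Bigl(10\bigl(4-K(F)\bigr)+2K(F)-8w(F)+8\ell(F)\Bigr)\le 0 .
\end{equation}
We distribute the four terms among the vertices. Call a node $s\in\Sigma_V$
{\it free} if the edge with diagram $\Sigma_V\setminus\{s\}$ lies in no flat
face. The number $b_V$ of free nodes satisfies $b_V+\sum_{\Delta\ni V}k=n$.

A $2$-face which is not ordinary lies in exactly one flat face. Subtracting
the identities~\eqref{phi} for the flat faces from the one for $P$, and using
Lemma~\ref{rem}, we get
\begin{equation}
\label{s1}
10\sum_F\bigl(4-K(F)\bigr)\ge
-5\sum_V\Bigl(b_V+\sum_{\Delta\ni V}X(\Delta)\Bigr).
\end{equation}

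The angles of ordinary $2$-faces at $V$ are the pairs of edges at $V$ not
lying in a common flat face. Counting ordered pairs gives
\begin{equation}
\label{s2}
2\sum_FK(F)=\sum_V\Bigl(b_V(n-1)+\sum_{\Delta\ni V}km\Bigr).
\end{equation}

The two nodes of a marked angle at $V$ lie in one component of $\Sigma_V$. If
the $2$-face is ordinary, both nodes are therefore free. The free nodes form
a union of components of $\Sigma_V$. By Lemma~\ref{pairs} and the trivial
bound $\binom{b_V}2$,
\begin{equation}
\label{s3}
8\sum_Fw(F)\le\sum_V4b_V\min(b_V-1,2D).
\end{equation}

By Lemma~\ref{pairs}, a component $L_i$ associated with $\Delta$ has at least
$(k_i+1)(k_i-2D)_+/2$ pairs of nodes at distance greater than $D$. Each pair
serves as the end nodes of $\alpha_0^\Delta/(k_i+1)$ edges of $\Delta$. So
$\Delta$ has at least $\alpha_0^\Delta z/2$ long edges. Each of them lies in
exactly $m$ ordinary $2$-faces, and hence
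\begin{equation}
\label{s4}
8\sum_F\ell(F)\ge\sum_V\sum_{\Delta\ni V}4p(\Delta)mz .
\end{equation}

Substituting \eqref{s1}--\eqref{s4} into \eqref{sum}, we obtain
$\sum_VC_V\le 0$, where
$$
C_V=b_V\bigl(n-2-4\min(b_V,2D+1)\bigr)+\sum_{\Delta\ni V}g(\Delta).
$$

If $V$ lies in no big face, then $C_V>0$ by parts (a) and (b) of
Lemma~\ref{num} and the inequality $n>8D+6$.

Let $V$ lie in a big face $\Delta$ of codimension $m$. The number $b_V$ and
the dimensions $k'$ of the other flat faces through $V$ add up to $m<n/3$.
With $\mu$ as in Lemma~\ref{num}(c), the first term of $C_V$ is at least
$b_V(n-2-\mu)$. By Lemma~\ref{num}(a), each of the other flat faces
contributes at least $k'(n-2-\mu)$. So $C_V\ge m(n-2-\mu)+g(\Delta)>0$ by
Lemma~\ref{num}(c).

Thus every $C_V$ is positive, which is a contradiction.\hfill\qed

\medskip
\noindent
{\bf Proof of the theorems.\ }
Let a reflection group $\Gamma$ divide $\Omega$. The closure of a component
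of the complement to the mirrors in $\Omega$ is a compact fundamental
polytope. It is perfect, because $\Gamma$ acts properly on $\Omega$. If
$n>62$, then $\Gamma$ is virtually abelian by Lemma~\ref{proj} and
Proposition~\ref{main}. A perfect polytope with virtually abelian group whose
images tile a properly convex domain is a simplex with diagram
$\widetilde A_n$, and the domain is then a simplex as well
(see~\cite[Prop.~26]{V71}, \cite{MV}, or the summary in~\cite[\S2]{Mar}).
This proves Theorem~\ref{t1}.

Theorem~\ref{t2} is immediate from Lemma~\ref{proj} and
Proposition~\ref{main}.

By Davis~\cite{Da}, a Coxeter group which is a virtual Poincar\'e duality
group of dimension $n$ is the direct product of a finite group and a Coxeter
group whose nerve is a homology $(n-1)$-sphere. Let $\Sigma$ be the diagram
of the second factor. If the group is not virtually abelian, $\Sigma$
satisfies {\sc (i)}. The group of a connected indefinite diagram contains
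$F_2$~\cite{MV}, and an infinite Coxeter group contains $\Z$. So, in the
absence of $\Z\times F_2$, condition {\sc (ii)} holds too, and $n\le 189$ by
Proposition~\ref{main}. This proves Theorem~\ref{t3}.\hfill\qed

\end{document}
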